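\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\ee}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Proj}{\operatorname{Proj}}

\begin{document}

\title[An analytic Kadec-Pe{\l}czy\'nski dichotomy]{An analytic Kadec-Pe{\l}czy\'nski dichotomy, and the theorems of Bourgain and Kalton-Roberts for operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Kadec-Pe{\l}czy\'nski dichotomy-type theorem for finite families of normal functionals. Its constants do not depend on the size of the family, and the splitting projections are replaced by multipliers from a prescribed subdiagonal algebra. We obtain non-commutative versions of two classical theorems:
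\begin{enumerate}[$(a)$]
\item (Bourgain) If $A$ is a finite subdiagonal algebra, or the algebra of upper triangular operators on $\ell_2$, then the predual of $A$ satisfies the non-commutative Khintchine inequality and has cotype $2$, and every operator from $A$ into a Hilbert space extends to the ambient von Neumann algebra.
\item (Kalton-Roberts) These algebras, the disc algebra, all C$^*$-algebras and all JB$^*$-triples are $K$-spaces.
\end{enumerate}
From $(b)$ we deduce that the Mackey-Gleason theorem is stable, with an absolute constant, in every JBW$^*$-algebra without type $I_2$ summand.
\end{abstract}

\maketitle

\section{Introduction}

The splitting lemma that originates in the work of M.I. Kadec and A. Pe{\l}czy\'nski \cite{KP} decomposes a subsequence of any bounded sequence in $L^1$ into an equi-integrable part and a disjointly supported part. It was extended to preduals of von Neumann algebras by N. Randrianantoanina \cite{Ran02} and by Y. Raynaud and Q. Xu \cite{RX}, and to preduals of JBW$^*$-algebras by F.J. Fern\'andez-Polo, A.M. Peralta and M.I. Ram\'irez \cite{FPR}. The conjecture on JBW$^*$-triples which closes \cite{FPR} was proved by A.M. Peralta and H. Pfitzner \cite{PP}.\smallskip

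These results belong to a wider programme, which asks how much of the Banach space theory of $L^1$ and $L^\infty$ survives without commutativity or associativity. Two of the deeper classical theorems are out of their reach. Both concern finite families, where passing to a subsequence is of no help, and the first concerns algebras that need not contain any non-trivial projection.\smallskip

The first is J. Bourgain's theorem \cite{Bou} that $L^1/H^1$ has cotype $2$ and that operators from $H^\infty$ into a Hilbert space extend to $L^\infty$. The non-commutative counterparts of $H^\infty$ are W. Arveson's subdiagonal algebras \cite{Arv}, the basic example being the upper triangular matrices. The interpolation theory of Hardy spaces is available in this setting (see \cite{Pi92} and \cite[\S 8]{PX}). For von Neumann algebras themselves, cotype $2$ of the predual is due to N. Tomczak-Jaegermann \cite{TJ}, and the Khintchine inequality to F. Lust-Piquard and G. Pisier \cite{LP}. However, we know of no earlier proof that the predual of the triangular algebra has any finite cotype. We shall prove that for every finite subdiagonal algebra $A\subseteq M$ and all $Y_1,\dots,Y_n$ in $A_*=L^1(M)/A_\perp$ we have, with absolute constants,
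$$\E\Big\|\sum_i\ee_iY_i\Big\|\ \approx\ \inf_{Y_i=[c_i+r_i]}\Big\|\Big(\sum_i c_i^*c_i\Big)^{\frac12}\Big\|_1+\Big\|\Big(\sum_i r_ir_i^*\Big)^{\frac12}\Big\|_1 .$$
Cotype $2$ and the extension theorem follow (see Theorem \ref{t Khintchine} and Corollary \ref{c Bourgain}).\smallskip

The second is the theorem of N.J. Kalton and J.W. Roberts \cite{KR} that a nearly additive set function is uniformly close to an additive one. Let us recall that a homogeneous real function $f$ on a Banach space $X$ is \emph{$\delta$-quasi-linear} if
$$|f(x+y)-f(x)-f(y)|\le\delta(\|x\|+\|y\|)\qquad(x,y\in X).$$
The space $X$ is a \emph{$K$-space} with constant $K$ if for every such $f$ there is a linear $\ell:X\to\mathbb R$ with $|f(x)-\ell(x)|\le K\delta\|x\|$ for all $x$. Equivalently, every quasi-Banach space whose quotient by a line is $X$ is locally convex. Spaces of non-trivial type are $K$-spaces and $\ell_1$ is not \cite{Kal78}, while commutative C$^*$-algebras are $K$-spaces by \cite{KR}. Kalton conjectured that $X$ is a $K$-space whenever $X^*$ has finite cotype (see \cite{Kal03,CC}). As far as we know, this has remained open for $K(\ell_2)$, $B(\ell_2)$ and the disc algebra. Theorem \ref{t K-space} settles these cases, together with all JB$^*$-triples and all finite subdiagonal algebras. It implies that a bounded, nearly additive function on the projections of a JBW$^*$-algebra without type $I_2$ summand is close to a linear functional (Theorem \ref{t Gleason}).\smallskip

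Sections 2 and 3 contain the splitting theorem, and the remaining sections contain the applications. The commutative model for our multipliers is the analytic cut-off technique of Bourgain and S.V. Kislyakov \cite{Bou,Kis}, and our majorants come from Rubio de Francia's iteration. Two further ingredients deal with non-commutativity. We compare densities through T. Kato's theorem on fractional powers \cite{Kato}, and we use two correlated sequences of signs to control rows and columns at once. In Section 5, the use of expanders is suggested by the concentrators of \cite{KR}, and the Poincar\'e inequality in von Neumann algebra preduals is essentially due to N. Ozawa \cite{Oz}.

\subsection{Background and notation}

The letter $C$ denotes absolute constants, which may change from line to line. Throughout, $M$ is a von Neumann algebra with a faithful normal tracial state $\tau$, acting on $L^2(M)$ by left multiplication. We write $|x|^2=x^*x$, and we refer to \cite{PX} for the spaces $L^p(M)$. We need three standard facts. For positive $a,b\in L^2(M)$,
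\begin{equation}\label{eq BKS}
\|a^{1/4}-b^{1/4}\|_8\le\|a-b\|_2^{1/4}
\end{equation}
(cf. \cite{Ric}). For $a\in M_+$ and $x\in M$, the Araki-Lieb-Thirring inequality \cite{Kos} gives
\begin{equation}\label{eq ALT}
\|a^{1/4}x\|_8^8\le\|(xx^*)^2a\|_2^2 .
\end{equation}
Finally, since the square root is operator monotone,
\begin{equation}\label{eq Douglas}
0\le a\le b\ \Longrightarrow\ a^{1/4}=\theta\, b^{1/4}\ \hbox{ for some contraction }\theta\in M.
\end{equation}

A \emph{finite subdiagonal algebra} is a weak$^*$-closed unital subalgebra $A\subseteq M$ such that $A+A^*$ is weak$^*$-dense in $M$ and the $\tau$-preserving conditional expectation onto $A\cap A^*$ is multiplicative on $A$. Examples are $M$ itself, the upper triangular $n\times n$ matrices and $H^\infty(\mathbb T;M_n)$. We set
$$A_\perp=\{y\in L^1(M):\tau(ya)=0\hbox{ for all }a\in A\},\qquad A_*=L^1(M)/A_\perp,$$
so that $A=(A_*)^*$. The class of $y$ in $A_*$ is denoted by $[y]$. Clearly $\|[y\chi]\|\le\|[y]\|\,\|\chi\|$ for $\chi\in A$.\smallskip

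There is a real-linear contraction $g\mapsto\widetilde g$ on the self-adjoint part of $L^2(M)$, the conjugation map, such that $g+i\widetilde g$ lies in the $L^2$-closure of $A$. If $g\in M_+$, then $1+g+i\widetilde g$ has a bounded inverse, which is a contraction belonging to $A$ (see \cite{Ran98,MW}).\smallskip

JB$^*$-triples form a class of Banach spaces containing all C$^*$-algebras and JB$^*$-algebras, and the dual of a JB$^*$-triple is the predual of a JBW$^*$-triple. By \cite{Horn,HN,CI}, such a predual is the $\ell_1$-sum of a subspace of a von Neumann algebra predual and of two spaces $L^1(\nu;F)$ with $\dim F\le27$. Hence it embeds into a von Neumann algebra predual with distortion at most $C$.

\section{Preliminaries: sectorial elements and analytic densities}

We say that $b\in M$ is \emph{sectorial} if $\re b$ is positive and invertible and
$$-2\re b\le\im b\le2\re b.$$
Sectorial elements form a convex cone which is stable under adjoints, and their spectra lie in the open right half-plane. With $\kappa=\pi^{-1}\sin(\pi/4)$, we have
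\begin{equation}\label{eq powers}
b^{-1/4}=\kappa\int_0^\infty t^{-1/4}(t+b)^{-1}dt,\qquad b^{1/4}=\kappa\int_0^\infty t^{1/4}\big(t^{-1}-(t+b)^{-1}\big)dt .
\end{equation}
If $b\in A$, then $b^{\pm1/4}\in A$, because $z^{\pm1/4}$ is a uniform limit of polynomials on a neighbourhood of the spectrum of $b$.\smallskip

Statement $(c)$ below is a case of Kato's theorem \cite{Kato}. We include its proof, since the intermediate estimates will be used again.

\begin{lemma}\label{l Kato}
Let $b$ be sectorial, $h=\re b$, $\gamma\in\{-\frac14,0,\frac14\}$ and $\xi,\zeta\in L^2(M)$. Then:
\begin{enumerate}[$(a)$]
\item $|\langle b\xi,\zeta\rangle|\le3\|h^{1/2}\xi\|\,\|h^{1/2}\zeta\|$;
\item $\displaystyle\int_0^\infty t^{2\gamma}\|h^{1/2}(t+b)^{-1}\xi\|^2dt\le C\|h^\gamma\xi\|^2$;
\item $\|b^\gamma h^{-\gamma}\|\le C$ and $\|h^{-\gamma}b^\gamma\|\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
We can write $b=h^{1/2}(1+iB)h^{1/2}$ with $B=B^*$ and $\|B\|\le2$, which gives $(a)$. The operator $h^{1/2}(t+b)^{-1}h^{1/2}=(th^{-1}+1+iB)^{-1}$ is a contraction. Thus the identity
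\begin{equation}\label{eq resolvent}
(t+b)^{-1}-(t+h)^{-1}=-i(t+b)^{-1}h^{1/2}Bh^{1/2}(t+h)^{-1}
\end{equation}
shows that $\|h^{1/2}(t+b)^{-1}\xi\|\le3\|h^{1/2}(t+h)^{-1}\xi\|$. Now $(b)$ follows from the spectral theorem, because for $s>0$,
$$\int_0^\infty\frac{t^{2\gamma}s}{(t+s)^2}\,dt=s^{2\gamma}\int_0^\infty\frac{t^{2\gamma}}{(t+1)^2}\,dt\le Cs^{2\gamma}.$$

For $\gamma=\pm\frac14$, we deduce from \eqref{eq powers}, \eqref{eq resolvent}, the Cauchy-Schwarz inequality and $(b)$ that
\begin{align*}
|\langle(b^\gamma-h^\gamma)\xi,\zeta\rangle|&\le2\kappa\int_0^\infty t^\gamma\|h^{1/2}(t+h)^{-1}\xi\|\,\|h^{1/2}(t+b^*)^{-1}\zeta\|\,dt\\
&\le C\|h^\gamma\xi\|\,\|\zeta\|.
\end{align*}
This proves the first inequality in $(c)$. The second is the first one for $b^*$.
\end{proof}

The next lemma provides a normal functional with an analytic density.

\begin{lemma}\label{l density}
For $y\in L^1(M)$ and $\eta>0$ there exist a sectorial $b\in A$ and $k\in L^{8/7}(M)$ such that
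$$\|y-k(\re b)^{1/4}\|_1\le\eta,\qquad\|k\|_{8/7}\le\|y\|_1^{7/8},\qquad\|\re b\|_2^2\le4\|y\|_1+\eta .$$
\end{lemma}

\begin{proof}
Put $w_0=|y|^{1/2}$, $w_{j+1}=|\widetilde{w_j}|$ and $g=\sum_{j\ge0}2^{-j}w_j$. Then
$$g\ge w_0,\qquad\|g\|_2^2\le4\|y\|_1,\qquad\pm\widetilde g\le\sum_j2^{-j}w_{j+1}\le2g.$$
The polar decomposition reads $y=v|y|^{7/8}w_0^{1/4}$. By \eqref{eq Douglas}, $y=kg^{1/4}$ with $\|k\|_{8/7}\le\|y\|_1^{7/8}$.\smallskip

Let $f=g+i\widetilde g$ and $s>0$. We claim that $1+sf$ has a contractive inverse $R_s\in A$. Indeed, let $g_n=\min(g,n)$ and $f_n=g_n+i\widetilde{g_n}$. Then $f_n\to f$ in $L^2(M)$, and $(1+sf_n)^{-1}$ is a contraction in $A$. By the resolvent identity these contractions form a Cauchy sequence in $L^2(M)$, and their limit is the required inverse.\smallskip

The element $fR_s=s^{-1}(1-R_s)$ belongs to $A$. In the algebra of operators affiliated with $M$ we have $fR_s=R_s^*(f+sf^*f)R_s$. Consequently,
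$$\re(fR_s)\ge R_s^*gR_s,\qquad\im(fR_s)=R_s^*\,\widetilde g\,R_s,$$
and $b_s=s+fR_s$ is sectorial. Since $\|1-R_s\|_2\le s\|f\|_2$, the contractions $R_s$ converge strong$^*$ to $1$ as $s\to0$. Hence $b_s\to f$ in $L^2(M)$. By \eqref{eq BKS} and H\"older's inequality, $k(\re b_s)^{1/4}\to y$ in $L^1(M)$. We take $b=b_s$ with $s$ small.
\end{proof}

\section{A dichotomy-type theorem for finite families of normal functionals}

Let $\Omega$ be a finite set with its uniform probability, and let $P$ be a symmetric stochastic matrix on $\Omega$. We denote by $(\omega,\omega')$ the random pair in which $\omega$ is uniform and $\omega'$ has conditional law $P(\omega,\cdot)$. Then $\omega'$ is uniform as well. The symbol $\E'$ stands for the expectation in $\omega'$ with $\omega$ fixed, so that $PF(\omega)=\E'F(\omega')$.

\begin{theorem}\label{t splitting}
Let $A\subseteq M$ be a finite subdiagonal algebra, and let $y:\Omega\to L^1(M)$ satisfy $\E\|y\|_1\le1$. For every $L\ge1$ and $\eta>0$ there exist
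$$\chi:\Omega\times\Omega\to A,\qquad k:\Omega\times\Omega\to L^{8/7}(M),\qquad h_0:\Omega\to M_+,$$
with $\E\|h_0\|_2^2\le5$, such that, for $h=Ph_0$:
\begin{enumerate}[$(a)$]
\item $\|\chi(\omega,\omega')\|\le C$, and for every $\omega$,
$$\E'|1-\chi|^2\le\frac CL,\qquad\E'|1-\chi^*|^2\le\frac CL;$$
\item for all $\omega,\omega'$,
$$\big\|y(\omega')\chi(\omega,\omega')-k(\omega,\omega')h(\omega)^{1/4}\big\|_1\le\eta,$$
and $\|k(\omega,\omega')\|_{8/7}\le CL^{1/4}\|y(\omega')\|_1^{7/8}$.
\end{enumerate}
\end{theorem}

To compare this with the classical dichotomy, let $P$ be the averaging operator and write $y=y\chi+y(1-\chi)$. By $(b)$, the first summand is controlled by a single density, which is a quantitative form of equi-integrability. By $(a)$, the second summand is carried by multipliers which behave on average like $L$ mutually orthogonal projections.

\begin{proof}
We may assume that $\eta\le1$. Apply Lemma \ref{l density} to each $y(\omega')$, with a parameter $\eta'\le\eta$ to be fixed below, and call the resulting elements $b(\omega')$ and $k_1(\omega')$. Put $h_0=\re b$ and define
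$$m=\E'b(\omega'),\qquad\beta=\frac1L\,b(\omega'),\qquad c=m+\beta,\qquad\chi=c^{-1/4}m^{1/4}.$$
The elements $m,\beta,c$ are sectorial and lie in $A$, so $\chi\in A$. Note that $m$ depends only on $\omega$, and that $\re m=h$. Writing $g=\re\beta$ and $H=\re c=h+g$, we have
\begin{equation}\label{eq average}
\E'g=\frac hL,\qquad g\le H,\qquad h\le H.
\end{equation}
By Lemma \ref{l Kato}$(c)$ and \eqref{eq Douglas},
\begin{equation}\label{eq Hm}
\|H^{-1/4}m^{1/4}\|\le\|H^{-1/4}h^{1/4}\|\,\|h^{-1/4}m^{1/4}\|\le C.
\end{equation}
Therefore $\|\chi\|\le\|c^{-1/4}H^{1/4}\|\,\|H^{-1/4}m^{1/4}\|\le C$.\smallskip

$(b)$ Since $h_0(\omega')\le LH$, the operator
$$\theta=h_0(\omega')^{1/4}\chi h^{-1/4}=\big(h_0(\omega')^{1/4}H^{-1/4}\big)\big(H^{1/4}c^{-1/4}\big)\big(m^{1/4}h^{-1/4}\big)$$
has norm at most $CL^{1/4}$. Let $k=k_1(\omega')\theta$. Then
$$y(\omega')\chi-kh^{1/4}=\big(y(\omega')-k_1(\omega')h_0(\omega')^{1/4}\big)\chi .$$
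The norm of this element is at most $C\eta'$, and we choose $\eta'$ so that $C\eta'\le\eta$.\smallskip

$(a)$ We have $1-\chi=(m^{-1/4}-c^{-1/4})m^{1/4}$. By \eqref{eq powers} and the two forms of the resolvent identity,
\begin{align}
1-\chi&=\kappa\int_0^\infty t^{-1/4}(t+c)^{-1}\beta\,(t+m)^{-1}m^{1/4}\,dt\label{eq column}\\
&=\kappa\int_0^\infty t^{-1/4}(t+m)^{-1}\beta\,(t+c)^{-1}m^{1/4}\,dt.\label{eq row}
\end{align}
Fix $\xi,\zeta\in L^2(M)$. Formula \eqref{eq column} and Lemma \ref{l Kato}$(a)$ bound $|\langle(1-\chi)\xi,\zeta\rangle|^2$ by
$$C\int_0^\infty t^{-1/2}\|g^{1/2}(t+m)^{-1}m^{1/4}\xi\|^2dt\ \int_0^\infty\|g^{1/2}(t+c^*)^{-1}\zeta\|^2dt .$$
As $g\le H$, the second integral is at most $C\|\zeta\|^2$, by Lemma \ref{l Kato}$(b)$. Thus $\|(1-\chi)\xi\|^2$ is at most $C$ times the first integral, in which only $g$ depends on $\omega'$. By \eqref{eq average} and Lemma \ref{l Kato}$(b)$ and $(c)$,
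\begin{align*}
\E'\|(1-\chi)\xi\|^2&\le\frac CL\int_0^\infty t^{-1/2}\|h^{1/2}(t+m)^{-1}m^{1/4}\xi\|^2dt\\
&\le\frac CL\|h^{-1/4}m^{1/4}\xi\|^2\le\frac CL\|\xi\|^2 .
\end{align*}

In the same way, \eqref{eq row} bounds $|\langle(1-\chi)\xi,\zeta\rangle|^2$ by
$$C\int_0^\infty t^{-1/2}\|g^{1/2}(t+c)^{-1}m^{1/4}\xi\|^2dt\ \int_0^\infty\|g^{1/2}(t+m^*)^{-1}\zeta\|^2dt .$$
This time the first integral is at most $C\|H^{-1/4}m^{1/4}\xi\|^2\le C\|\xi\|^2$, by Lemma \ref{l Kato}$(b)$ and \eqref{eq Hm}. Hence
$$\E'\|(1-\chi^*)\zeta\|^2\le\frac CL\int_0^\infty\|h^{1/2}(t+m^*)^{-1}\zeta\|^2dt\le\frac CL\|\zeta\|^2,$$
which completes the proof.
\end{proof}

\section{Bourgain's theorem for subdiagonal algebras}

In this section $\Omega=\{-1,1\}^n$, and $\ee_B=\prod_{i\in B}\ee_i$ are the Walsh functions. For $x=(x_1,\dots,x_n)\in M^n$ we put
$$\|x\|_{RC}=\max\Big\{\Big\|\sum_ix_i^*x_i\Big\|,\ \Big\|\sum_ix_ix_i^*\Big\|\Big\}^{1/2}.$$
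The norm of $\sum_i\ee_ix_i$ is not controlled by $\|x\|_{RC}$, but its action on polynomials of low degree is. This is the familiar estimate for creation and annihilation operators.

\begin{lemma}\label{l chaos}
Let $\|x\|_{RC}\le1$ and $S(\ee)=\sum_i\ee_ix_i$. If $v:\Omega\to L^2(M)$ is a Walsh polynomial of degree at most $j$, then $Sv$ has degree at most $j+1$, and
$$\E\|Sv\|_2^2\le4(j+1)\,\E\|v\|_2^2.$$
\end{lemma}

\begin{proof}
For $v=\sum_B\ee_Bv_B$ define $S^+v=\sum_B\ee_B\sum_{i\in B}x_iv_{B\setminus\{i\}}$. If $v$ has degree at most $j$, the Cauchy-Schwarz inequality gives
$$\E\|S^+v\|_2^2\le(j+1)\sum_B\sum_i\|x_iv_B\|_2^2\le(j+1)\,\E\|v\|_2^2 .$$
The operator $S-S^+$ lowers the degree by one, and it is the adjoint of $(S^*)^+$. Its norm on polynomials of degree at most $j$ is therefore at most $\sqrt j$.
\end{proof}

Given $Y=(Y_1,\dots,Y_n)\in(A_*)^n$, let
$$\rho(Y)=\sup\Big\{\Big|\sum_i\langle Y_i,x_i\rangle\Big|:\ x\in A^n,\ \|x\|_{RC}\le1\Big\}.$$
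By the duality of row and column spaces (cf. \cite{LP,PX}) and the Hahn-Banach theorem, $\rho(Y)$ is the infimum displayed in the introduction.

\begin{theorem}\label{t Khintchine}
Let $A$ be a finite subdiagonal algebra. For every $n$ and every $Y\in(A_*)^n$,
$$\E\Big\|\sum_i\ee_iY_i\Big\|\le\rho(Y)\le C\,\E\Big\|\sum_i\ee_iY_i\Big\| .$$
\end{theorem}

\begin{proof}
The first inequality follows from $\E\|\sum_i\ee_ic_i\|_1\le\|(\sum_ic_i^*c_i)^{1/2}\|_1$ and its analogue for rows. For the second, we may assume that $\E\|\sum_i\ee_iY_i\|=\frac12$. Choose $y:\Omega\to L^1(M)$ with $[y(\ee)]=\sum_i\ee_iY_i$ and $\E\|y\|_1\le1$.\smallskip

Let $\ee'_i=\sigma_i\ee_i$, where the signs $\sigma_i$ have mean $\frac12$ and are independent of each other and of $\ee$. The transition matrix $P$ from $\ee$ to $\ee'$ is symmetric, and $P\ee_B=2^{-|B|}\ee_B$. We apply Theorem \ref{t splitting} to $y$ and $P$, with $\eta=1/n$ and with $L$ to be chosen.\smallskip

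Fix $x\in A^n$ with $\|x\|_{RC}\le1$, and put $S=\sum_i\ee_ix_i$. Since $(1-\chi)S$ takes values in $A$, we have
\begin{equation}\label{eq split}
\frac12\sum_i\langle Y_i,x_i\rangle=\E\,\tau\big(y(\ee')S(\ee)\big)=\E\,\tau\big(y(\ee')\chi S(\ee)\big)+\sum_i\langle Y_i,z_i\rangle,
\end{equation}
where $z_i=\E\big(\ee_i'(1-\chi)S(\ee)\big)\in A$.\smallskip

We begin with the first summand. As $\|S\|\le n$, Theorem \ref{t splitting}$(b)$, H\"older's inequality and \eqref{eq ALT} yield
\begin{align*}
\big|\E\,\tau\big(y(\ee')\chi S\big)\big|&\le1+\big(\E\|k\|_{8/7}^{8/7}\big)^{7/8}\big(\E\|h^{1/4}S\|_8^8\big)^{1/8}\\
&\le1+CL^{1/4}\big(\E\|SS^*SS^*h\|_2^2\big)^{1/8}.
\end{align*}
Here $h=Ph_0$ and $S$ are functions of $\ee$ alone. The homogeneous part of degree $j$ of $h$ has norm at most $2^{-j}\sqrt5$ in $L^2(\Omega;L^2(M))$. Four applications of Lemma \ref{l chaos} show that
$$\big(\E\|SS^*SS^*h\|_2^2\big)^{1/2}\le\sum_{j\ge0}16(j+4)^2\,2^{-j}\sqrt5\le C.$$
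The first summand in \eqref{eq split} is thus bounded by $CL^{1/4}$.\smallskip

We claim that $\|z\|_{RC}\le CL^{-1/2}$. Let $\xi$ be a unit vector in $L^2(M)$. The vector $S(\ee)\xi$ does not depend on $\ee'$. Hence Bessel's inequality and Theorem \ref{t splitting}$(a)$ give
$$\sum_i\|z_i\xi\|^2\le\E\|(1-\chi)S(\ee)\xi\|^2\le\frac CL\,\E\|S(\ee)\xi\|^2\le\frac CL .$$
For the adjoints, take $\zeta_i\in L^2(M)$ with $\sum_i\|\zeta_i\|^2\le1$, and put $v=\sum_i\ee_i'\zeta_i$. Once $\sigma$ is fixed, $v$ is a polynomial of degree one in $\ee$. So $\E\|S(\ee)v\|^2\le8$ by Lemma \ref{l chaos}. It follows from Theorem \ref{t splitting}$(a)$ that
$$\Big|\sum_i\langle z_i^*\xi,\zeta_i\rangle\Big|=\big|\E\langle(1-\chi^*)\xi,S(\ee)v\rangle\big|\le CL^{-1/2}.$$
Therefore $\sum_i\|z_i^*\xi\|^2\le C/L$, and the claim is proved.\smallskip

Taking the supremum over $x$ in \eqref{eq split}, we arrive at
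$$\tfrac12\rho(Y)\le CL^{1/4}+CL^{-1/2}\rho(Y).$$
Since $\rho(Y)$ is finite, a sufficiently large absolute constant $L$ gives $\rho(Y)\le C$.
\end{proof}

\begin{corollary}\label{c Bourgain}
Let $A\subseteq M$ be a finite subdiagonal algebra.
\begin{enumerate}[$(a)$]
\item For every $x\in A^n$ there is $X:\Omega\to A$ with $\E(\ee_iX)=x_i$ for all $i$ and $\max_\ee\|X(\ee)\|\le C\|x\|_{RC}$.
\item The spaces $A_*$ and $A^*$ have cotype $2$, with an absolute constant.
\item For every bounded operator $T$ from $A$ into a Hilbert space there are states $\varphi,\psi$ of $M$ such that
$$\|Tx\|^2\le C\|T\|^2\big(\varphi(x^*x)+\psi(xx^*)\big)\qquad(x\in A).$$
In particular, $T$ extends to $M$ with norm at most $C\|T\|$.
\item Every bounded bilinear form $U$ of finite rank on $A\times A$ extends to $M\times M$ with norm at most $C\|U\|$.
\end{enumerate}
\end{corollary}

\begin{proof}
$(a)$ By Theorem \ref{t Khintchine}, the functional $\sum_i\ee_iY_i\mapsto\sum_i\langle Y_i,x_i\rangle$ has norm at most $C\|x\|_{RC}$ on a subspace of $L^1(\Omega;A_*)$. Let $X$ be a Hahn-Banach extension of it.\smallskip

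$(b)$ For $\phi_i\in A^*$ and $x\in A^n$, statement $(a)$ gives
$$\Big|\sum_i\phi_i(x_i)\Big|=\Big|\E\Big\langle\sum_i\ee_i\phi_i,X\Big\rangle\Big|\le C\Big(\sum_i\|x_i\|^2\Big)^{1/2}\E\Big\|\sum_i\ee_i\phi_i\Big\| .$$
So $A^*$ has cotype $2$, and so does its subspace $A_*$.\smallskip

$(c)$ Bessel's inequality and $(a)$ give
$$\sum_i\|Tx_i\|^2\le\E\|TX\|^2\le C\|T\|^2\|x\|_{RC}^2.$$
The usual Hahn-Banach separation argument produces $\varphi$ and $\psi$. Then $T$ is bounded for a Hilbertian seminorm defined on all of $M$, and we extend it by means of an orthogonal projection.\smallskip

$(d)$ By Pisier's theorem \cite{Pi80}, a finite rank operator $u:E\to F$, where $E^*$ and $F$ have cotype $2$, factors through a Hilbert space with norm at most $K\|u\|$. Here $K$ depends only on the two cotype constants. By $(b)$, this applies to the operator $A\to A^*$ associated with $U$. Thus $U(x,x')=\langle T_1x,T_2x'\rangle$, where $T_1$ and $T_2$ map $A$ into a Hilbert space and its dual, and $\|T_1\|\,\|T_2\|\le C\|U\|$. We extend both operators by $(c)$.
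\end{proof}

By $(d)$, every bilinear form on the upper triangular $n\times n$ matrices extends to all $n\times n$ matrices, with a loss independent of $n$. The non-commutative Grothendieck inequality \cite{Haa} therefore holds for triangular matrices.

\begin{remark}\label{r triangular}
Let $A$ be the algebra of bounded upper triangular operators on $\ell_2$, or $H^\infty(\mathbb T;B(\ell_2))$. Compression to the first $n$ coordinates is a normal contractive projection of $A$ onto a finite subdiagonal algebra $A_n$, and it does not increase $\|\cdot\|_{RC}$. The spaces $(A_n)_*$ embed isometrically into $A_*$, and their increasing union is dense. Hence Theorem \ref{t Khintchine} holds for $A$, and so does Corollary \ref{c Bourgain}, with the same proof. The same density argument applies to Proposition \ref{p Poincare} below.
\end{remark}

\section{A Kalton-Roberts theorem for JB$^*$-triples and subdiagonal algebras}

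Let now $\Omega$ be the vertex set of a finite regular graph, and let $P$ be its normalised adjacency matrix. Thus $(\omega,\omega')$ is a random oriented edge. We denote by $\lambda$ the norm of $P-\E$ on $L^2(\Omega)$.

\begin{proposition}\label{p Poincare}
There is an absolute constant $\lambda_0>0$ with the following property. Let $Z$ be the predual of a finite subdiagonal algebra or of a JBW$^*$-triple. If $\lambda\le\lambda_0$, then every $Y:\Omega\to Z$ satisfies
\begin{equation}\label{eq Poincare}
\E\|Y-\E Y\|\le C\,\E\|Y(\omega)-Y(\omega')\| .
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $\E Y=0$ and $\E\|Y\|=\frac12$. We have to bound $D=\E\|Y(\omega)-Y(\omega')\|$ from below.\smallskip

Suppose first that $Z=A_*$. Choose $y$ with $[y]=Y$ and $\E\|y\|_1\le1$, and apply Theorem \ref{t splitting} with $\eta=1/L$. Put
$$k_0=\E'k,\qquad\bar h=\E h_0,\qquad z=k_0\bar h^{1/4}.$$
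Then $(\E\|k_0\|_{8/7}^{8/7})^{7/8}\le CL^{1/4}$ and $\E\|h-\bar h\|_2^2\le5\lambda^2$. Moreover,
\begin{align*}
Y(\omega)-[z(\omega)]&=\big[y(\omega)(1-\E'\chi)\big]+\E'\big[(y(\omega)-y(\omega'))\chi\big]\\
&\quad+\E'\big[y(\omega')\chi-kh^{1/4}\big]+\big[k_0(h^{1/4}-\bar h^{1/4})\big].
\end{align*}
Theorem \ref{t splitting}$(a)$ gives $\|1-\E'\chi\|\le CL^{-1/2}$. We use $\chi\in A$ in the second term, Theorem \ref{t splitting}$(b)$ in the third, and \eqref{eq BKS} with H\"older's inequality in the fourth. This yields
$$\E\|Y-[z]\|\le CL^{-1/2}+CD+C(L\lambda)^{1/4}.$$
The operator $P-\E$ has norm at most $2$ on $L^1(\Omega;L^1(M))$ and at most $\lambda$ on $L^2(\Omega;L^2(M))$. By interpolation, its norm on $L^{8/7}(\Omega;L^{8/7}(M))$ is at most $2\lambda^{1/4}$. As $\bar h$ is constant and $\|\bar h\|_2^2\le5$, we get $\E\|(P-\E)z\|_1\le C(L\lambda)^{1/4}$. Finally, from
$$Y=(Y-PY)+(P-\E)(Y-[z])+(P-\E)[z]$$
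we obtain $\frac12\le CD+CL^{-1/2}+C(L\lambda)^{1/4}$. It remains to choose $L$ large, and then $\lambda_0\le\frac12$ small.\smallskip

For JBW$^*$-triples it is enough to treat $Z=L^1(N)$, where $N$ is an arbitrary von Neumann algebra. Here we follow Ozawa's argument \cite{Oz}. By \'E. Ricard's estimates \cite{Ric} and homogeneity, the Mazur map $\mathcal M:v|y|\mapsto v|y|^{1/2}$ from $L^1(N)$ to $L^2(N)$ satisfies
\begin{gather*}
\|\mathcal My-\mathcal My'\|_2^2\le C\|y-y'\|_1,\\
\|y-y'\|_1\le C\|\mathcal My-\mathcal My'\|_2\,(\|y\|_1+\|y'\|_1)^{1/2}.
\end{gather*}
Let $\xi=\mathcal MY$, and let $\omega''$ be an independent copy of $\omega$. Then
\begin{align*}
\tfrac14\le\big(\E\|Y(\omega)-Y(\omega'')\|_1\big)^2&\le C\,\E\|\xi(\omega)-\xi(\omega'')\|_2^2\\
&\le\frac C{1-\lambda}\,\E\|\xi(\omega)-\xi(\omega')\|_2^2\le CD.\qedhere
\end{align*}
\end{proof}

By duality, \eqref{eq Poincare} breaks a long linear relation into relations of bounded length. This is all that quasi-linearity requires. In what follows, complex spaces are regarded as real ones.

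\begin{theorem}\label{t K-space}
There is an absolute constant $K$ such that each of the following is a $K$-space with constant $K$:
\begin{enumerate}[$(a)$]
\item every JB$^*$-triple, and in particular every C$^*$-algebra;
\item the self-adjoint part of every JB$^*$-algebra;
\item every finite subdiagonal algebra, and the two algebras of Remark \ref{r triangular};
\item the disc algebra.
\end{enumerate}
\end{theorem}

\begin{proof}
Case $(b)$ follows from $(a)$ by composing with $x\mapsto\frac12(x+x^*)$. Let $X$ be one of the other spaces. Then \eqref{eq Poincare} holds for a space $Z$ which is the dual or a predual of $X$. For the disc algebra we use the F. and M. Riesz theorem, by which the dual is the $\ell_1$-sum of $L^1/H^1_0$ and an $L^1$-space. Fix an integer $d$ for which there are arbitrarily large $d$-regular graphs with $\lambda\le\lambda_0$ \cite{LPS}, and consider one of them.\smallskip

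We claim that every $x:\Omega\to X$ with $\sum_\omega x(\omega)=0$ and $\max\|x\|\le r$ can be written as
\begin{equation}\label{eq flow}
x(\omega)=\frac1d\sum_{\omega'\sim\omega}\big(z(\omega,\omega')-z(\omega',\omega)\big),\qquad\max\|z\|\le Cr.
\end{equation}
The linear map $z\mapsto x$ defined by this formula is in duality with the map $Y\mapsto Y(\omega)-Y(\omega')$. By \eqref{eq Poincare},
$$|\E\langle Y,x\rangle|\le Cr\,\E\|Y(\omega)-Y(\omega')\|\qquad(Y:\Omega\to Z).$$
If $X=Z^*$, the Hahn-Banach theorem gives $z$. If $Z=X^*$, it shows that $x$ lies in the closure of the image of the ball of radius $Cr$. The successive approximation used in the open mapping theorem then gives $z$.\smallskip

Let $f:X\to\mathbb R$ be $\delta$-quasi-linear. By induction,
$$\Big|f\Big(\sum_{j\le N}u_j\Big)-\sum_{j\le N}f(u_j)\Big|\le N\delta\sum_{j\le N}\|u_j\|\qquad(u_j\in X).$$
Applying this to the $2d$ terms in \eqref{eq flow}, we get
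$$\Big|f(x(\omega))-\frac1d\sum_{\omega'\sim\omega}\big(f(z(\omega,\omega'))-f(z(\omega',\omega))\big)\Big|\le C\delta r,$$
since $d$ is an absolute constant. When we add over $\omega$, the terms containing $z$ cancel. Hence $|\sum_\omega f(x(\omega))|\le C\delta r|\Omega|$.\smallskip

Now let $x_1,\dots,x_N$ be non-zero vectors with sum zero, and put $s=\sum_i\|x_i\|$. If the graph is large enough, we can partition $\Omega$ into sets $\Omega_i$ with $|\Omega_i|\ge|\Omega|\,\|x_i\|/(2s)$. Define $x(\omega)=x_i/|\Omega_i|$ on $\Omega_i$. We may then take $r=2s/|\Omega|$, and the homogeneity of $f$ gives
\begin{equation}\label{eq zero sum}
\Big|\sum_if(x_i)\Big|\le K\delta\sum_i\|x_i\|\qquad\hbox{whenever }\sum_ix_i=0,
\end{equation}
with $K$ an absolute constant. Set
$$p(x)=\inf\Big\{\sum_i\big(f(x_i)+K\delta\|x_i\|\big):\ x=\sum_ix_i\Big\}.$$
By \eqref{eq zero sum}, $f(x)-K\delta\|x\|\le p(x)\le f(x)+K\delta\|x\|$. So $p$ is finite, and it is clearly sublinear. Any linear $\ell\le p$ satisfies $\ell(x)-f(x)\le K\delta\|x\|$. Replacing $x$ with $-x$ gives the opposite inequality.
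\end{proof}

\section{A stable Mackey-Gleason theorem for JBW$^*$-algebras}

Let $J$ be a JBW$^*$-algebra without type $I_2$ direct summand, and let $\Proj(J)$ be its set of projections. The Mackey-Gleason theorem asserts that every bounded function $\mu:\Proj(J)\to\mathbb R$ which is additive on orthogonal pairs extends to a bounded linear functional on $J_{sa}$. For von Neumann algebras this is due to L.J. Bunce and J.D.M. Wright \cite{BW}, and for JBW$^*$-algebras to G.M. Escolano, A.M. Peralta and A.R. Villena \cite{EPV}. The von Neumann algebra case of our last result uses only \cite{BW}.

\begin{theorem}\label{t Gleason}
Let $J$ be a JBW$^*$-algebra without type $I_2$ direct summand, and let $\delta>0$. Suppose that $\mu:\Proj(J)\to\mathbb R$ is bounded and that
$$|\mu(p+q)-\mu(p)-\mu(q)|\le\delta\qquad\hbox{whenever }p\perp q.$$
Then there is a bounded linear functional $\varphi$ on $J_{sa}$ such that
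$$|\mu(p)-\varphi(p)|\le C\delta\qquad\hbox{for every }p\in\Proj(J),$$
where $C$ is an absolute constant. If $\mu\ge0$, then $\varphi$ can be chosen positive.
\end{theorem}

\begin{proof}
Suppose that no such constant exists. After subtracting functionals and normalising, we find algebras $J_n$ and functions $\mu_n$ satisfying the hypotheses with $\delta_n\to0$, such that $|\mu_n|\le2$ and
\begin{equation}\label{eq far}
\inf_\varphi\ \sup_{p\in\Proj(J_n)}|\mu_n(p)-\varphi(p)|=1 .
\end{equation}
Note that $|\mu_n(0)|\le\delta_n$. Let $\mathcal U$ be a free ultrafilter on $\mathbb N$. The $\ell_\infty$-sum of the algebras $J_n$ has no type $I_2$ summand, and $(p_n)\mapsto\lim_{\mathcal U}\mu_n(p_n)$ is bounded and additive on its projections. It therefore extends to a bounded linear functional $\Phi$ on the self-adjoint part. By the spectral theorem, $\Phi$ vanishes on sequences which are zero on a set in $\mathcal U$. Hence it vanishes on all sequences with $\lim_{\mathcal U}\|x_n\|=0$.\smallskip

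Choose Borel functions $e_j:[0,1]\to\{0,1\}$ with $t=\sum_{j\ge1}2^{-j}e_j(t)$ for all $t$. For a norm-one element $x\in(J_n)_{sa}$, define
$$f_n(x)=\sum_{j\ge1}2^{-j}\big(\mu_n(e_j(x^+))-\mu_n(e_j(x^-))\big).$$
This function is odd, so it extends to a homogeneous function on $(J_n)_{sa}$. We have $|f_n(x)|\le4\|x\|$, and $|f_n(p)-\mu_n(p)|\le\delta_n$ for every projection $p$. All the series involved converge uniformly in $n$, and consequently
\begin{equation}\label{eq limit}
\lim_{\mathcal U}f_n(x_n)=\Phi\big((x_n)\big)
\end{equation}
whenever each $x_n$ has norm $0$ or $1$. By homogeneity and the vanishing property of $\Phi$, the same holds for every bounded self-adjoint sequence.\smallskip

Let $\eta_n\le8$ be the least constant for which $f_n$ is $\eta_n$-quasi-linear. Choose $x_n,y_n$ with $\|x_n\|+\|y_n\|=1$ and
$$|f_n(x_n+y_n)-f_n(x_n)-f_n(y_n)|\ge\eta_n/2.$$
As $\Phi$ is linear, \eqref{eq limit} shows that $\lim_{\mathcal U}\eta_n=0$. Theorem \ref{t K-space}$(b)$ provides linear functionals $\ell_n$ with $|f_n(x)-\ell_n(x)|\le K\eta_n\|x\|$. They are bounded, because $f_n$ is bounded on the unit ball. Then \eqref{eq far} gives $1\le K\eta_n+\delta_n$ for all $n$, which is impossible.\smallskip

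Finally, if $\mu\ge0$, then $\varphi\ge-C\delta$ on projections. Each $0\le x\le1$ equals $\sum_j2^{-j}e_j(x)$, so the negative part of $\varphi$ has norm at most $C\delta$. We replace $\varphi$ with its positive part.
\end{proof}

Type $I_2$ summands must be excluded, since the $2\times2$ matrices already carry exactly additive measures which are not linear. For commutative von Neumann algebras, Theorem \ref{t Gleason} is the theorem of Kalton and Roberts.\smallskip

We have not proved Kalton's conjecture for general Banach spaces. Also, the rank condition in Corollary \ref{c Bourgain}$(d)$ comes from Pisier's factorisation theorem, and we have not been able to remove it. We expect that it is unnecessary.

\begin{conjecture}
Let $A\subseteq M$ be a finite subdiagonal algebra. Then every bounded bilinear form on $A\times A$ extends to a bounded bilinear form on $M\times M$.
\end{conjecture}

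\end{document}
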